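# Iterated cones and the Rouquier dimension of wrapped Fukaya categories

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Prerequisites. 3. The barcode dimension. 4. Proof of the main theorem.

## 1. Introduction

We prove that every object of the wrapped Fukaya category of a $2n$-dimensional Weinstein manifold can be built from one fixed object with at most $n$ cones.

Fix a field $k$. The *Rouquier dimension* $\operatorname{Rdim}$ of a triangulated category is the least $d$ for which some object $G$ has the following property: every object is obtained from $G$ by finite sums, shifts, summands and at most $d$ cones [Ro]. Orlov conjectured that $\operatorname{Rdim}D^b\mathrm{Coh}(Z)=\dim Z$ for every smooth projective variety $Z$, and proved this for curves [Or2]. Mirror symmetry suggests the corresponding question: does the Fukaya category of a symplectic manifold of dimension $2n$ have Rouquier dimension at most $n$?

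Bai and Côté [BaC] studied this question for Weinstein pairs. Assuming that the pair admits a polarization, they obtained the bound $n$ for $n\le 3$ and the bound $2n-3$ for $n>3$. Their argument uses an arboreal skeleton, and the loss occurs because trees with five or more vertices need not be Dynkin diagrams. Hanlon, Hicks and Lazarev [HHL1] gave further bounds in terms of Morse functions, action values and Weinstein embeddings. To our knowledge, the bound $n$ has remained open for $n\geq 4$, even in the polarizable case. We establish it in all dimensions and without a polarization.

**Theorem A.** *Let $X$ be a Weinstein manifold of dimension $2n$, and let $F$ be a Weinstein hypersurface, possibly empty, in its ideal boundary. Then*
$$\operatorname{Rdim}\operatorname{Perf}\mathcal W(X,F)\le n .$$

This holds over any field and for any grading and orientation data. It is sharp for every $n$, because $\operatorname{Perf}\mathcal W(T^*T^n)\simeq \operatorname{Perf}k[x_1^{\pm1},\dots,x_n^{\pm1}]$ has dimension $n$.

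Our argument uses iterated cone decompositions like those of Biran and Cornea [BC1]. A Lagrangian cobordism in $\mathbb C\times M$ gives an iterated cone decomposition in the Fukaya category of $M$, and concatenating cobordisms refines such decompositions. The first statement extends to Lefschetz fibrations [BC2]. The length of these decompositions grows with the number of ends or critical points, so they do not directly give a bound in terms of $n$.

We therefore keep each decomposition as a single filtered object. A filtered complex, however long, is a direct sum of bars, so one filtration costs no cones. Refinement merges two filtrations into one, and we show that this costs at most one cone.

To keep count, we attach to a dg category $\mathcal C$ a number $\operatorname{bdim}\mathcal C$, its *barcode dimension* (§3.1). It vanishes for $\mathcal C=k$, and it bounds the Rouquier dimension when $\mathcal C$ is smooth. Theorem A follows, by induction on $n$, from the next statement, which is our main result.

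**Theorem B.** *Let $V_1,\dots,V_p$ be objects of a dg category $\mathcal B$, and let $\mathcal A$ be the associated directed category. Then, whatever the value of $p$,*
$$\operatorname{bdim}\mathcal A\le\operatorname{bdim}\mathcal B+1 .$$

*Organization of the paper.* Section 2 collects the algebraic conventions and the results from Floer theory that we quote. Section 3 defines the barcode dimension and compares it with the Rouquier dimension. Section 4 proves both theorems and the corollaries. The rest of this introduction states those corollaries and describes the argument.

### 1.1. Further context and corollaries

Rouquier showed that $\operatorname{Rdim}D^b\mathrm{Coh}(Z)\ge\dim Z$ for a reduced separated scheme $Z$ of finite type [Ro]. Theorem A thus has the following immediate consequence.

**Corollary 1.1.** *Let $Z$ be such a scheme, of dimension $n$. If $D^b\mathrm{Coh}(Z)\simeq\operatorname{Perf}\mathcal W(X,F)$ for a Weinstein pair of dimension $2n$, then $\operatorname{Rdim}D^b\mathrm{Coh}(Z)=n$.*

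Theorem B also applies directly to varieties, with no use of mirror symmetry.

**Corollary 1.2.** *Let $k$ be algebraically closed. Let $S$ be a smooth projective rational surface with an anticanonical divisor that is a cycle of rational curves, possibly an irreducible nodal curve. Then $\operatorname{Rdim}D^b\mathrm{Coh}(S)=2$.*

For example, Orlov's conjecture holds for the blow-up of $\mathbb P^2$ at any number of smooth points of a nodal cubic. The closest earlier cases are del Pezzo surfaces [BF], blow-ups of $\mathbb P^2$ in at most nine points [Pi], toric varieties [HHL2, FH], and the log Calabi–Yau surfaces with a Weinstein mirror treated in [BaC]. Corollary 1.2 places no condition on the Picard rank or on the complex structure. We do not prove Orlov's conjecture in general.

### 1.2. Outline of the proof of Theorem B

An $\mathcal A$-module amounts to an iterated cone decomposition over $\mathcal B$ whose $i$-th term is a sum of shifts of $V_i$. Morphisms are filtered morphisms that act on the graded pieces only through the multiplicity spaces. Hence the diagonal of $\mathcal A$ differs from a filtered diagonal of $\mathcal B$ by one elementary correction term.

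For the induction, this must be done in the presence of a second filtration. There is no barcode decomposition for two filtrations, so one expects to pay one cone for separating them and another for the correction term. We avoid the second payment by using the equivalence
$$i\le i'\text{ and } j\le j'\quad\Longleftrightarrow\quad (i,j)\le_{\rm lex}(i',j')\text{ and } j\le j' .$$
The lexicographic order is the refinement of one decomposition by the other, and it is again a single filtration. The remaining condition $j\le j'$ has a resolution with two terms. The correction term is already defined on the refined filtration, so it can be attached in the same step as that resolution.

**Remark 1.3.** a. The use of Dynkin quivers to avoid cones comes from [BaC]. Bounding the Rouquier dimension by resolving the diagonal is standard [Ro, BF].

b. The link between directed categories, Lefschetz fibrations and anticanonical divisors is due to Kontsevich and Seidel; see [Se]. Filtered cone decompositions are used for a different purpose in [ABC].

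## 2. Prerequisites

### 2.1. Modules and bimodules

All dg categories are small and $k$-linear. We replace $A_\infty$-categories by quasi-equivalent dg categories. We write everything for $\mathbb Z$-gradings; the proofs of Theorems A and B are the same for $\mathbb Z/2$-gradings.

A $(\mathcal C,\mathcal C')$-bimodule $M$ assigns a complex $M(x,y)$ to $x\in\mathcal C$ and $y\in\mathcal C'$, contravariantly in $x$ and covariantly in $y$. Tensor products over dg categories are derived. The diagonal bimodule is $\Delta_{\mathcal C}(x,y)=\mathcal C(x,y)$, and $\mathcal C$ is *smooth* if $\Delta_{\mathcal C}$ is perfect. Modules are right modules, and $\operatorname{Perf}\mathcal C$ denotes the perfect, equivalently compact, ones.

Given objects $V_1,\dots,V_p$ of $\mathcal B$, the *directed category* $\mathcal A$ has objects $1,\dots,p$ and
$$\mathcal A(i,i')=\begin{cases}\mathcal B(V_i,V_{i'})& i<i',\\ k\cdot \mathrm{id} & i=i',\\ 0& i>i'.\end{cases}$$

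### 2.2. Cone decompositions

Let $\mathcal S$ be a class of objects of a triangulated category. Adapting the terminology of [BC1], an object $Z$ has a *cone decomposition of length $m$ over $\mathcal S$* if there are exact triangles
$$Z_{a-1}\to Z_a\to S_a\to Z_{a-1}[1],\qquad 0\le a\le m,$$
with $Z_{-1}=0$, $Z_m\cong Z$ and $S_a\in\mathcal S$. Thus the length is the number of cones taken after the first term.

Let $\operatorname{add}G$ consist of the summands of finite sums of shifts of $G$. The Rouquier dimension is at most $m$ if, for some $G$, every object is a retract of one with a cone decomposition of length $m$ over $\operatorname{add}G$.

The next lemma is a form of an argument from [BvdB] and [Ro].

**Lemma 2.1.** *Let $\mathcal S^0$ be a class of compact objects. Suppose that every morphism from a compact object to an object of $\mathcal S$ factors through an object of $\mathcal S^0$. Let $Z$ have a cone decomposition of length $m$ over $\mathcal S$. Then every morphism $f:P\to Z$ with $P$ compact factors through an object with a cone decomposition of length $m$ over $\mathcal S^0$.*

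*Proof.* The case $m=0$ is the hypothesis. For $m>0$, factor $P\to Z\to S_m$ through some $S^0\in\mathcal S^0$, and let $P'$ be the fibre of $P\to S^0$. Then $P'$ is compact, and $P'\to P\to Z$ lifts to $Z_{m-1}$. By induction this lift factors through an object $Z'$ with a decomposition of length $m-1$ over $\mathcal S^0$.

The homotopy pushout $Z''$ of $P\leftarrow P'\to Z'$ sits in a triangle $Z'\to Z''\to S^0$. The maps $P\to Z$ and $Z'\to Z$ agree on $P'$, so $f$ factors through $Z''$. ∎

### 2.3. Barcodes

For a condition $\mathsf C$, write $[\mathsf C]=k$ if it holds and $[\mathsf C]=0$ otherwise. When a module is described by such symbols, its structure maps are the identity wherever source and target are both $k$.

Let $A_q$ be the category with objects $1,\dots,q$ and $A_q(a,b)=[a\le b]$. A dg module over $A_q$ is, up to quasi-isomorphism, a complex with a filtration in $q$ steps.

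**Lemma 2.2.** *Every dg module over $A_q$ is quasi-isomorphic to a direct sum of shifts of the $q(q+1)/2$ interval modules $c\mapsto[a\le c\le b]$.*

Indeed, $A_q$ is hereditary, so a dg module is quasi-isomorphic to its cohomology. The cohomology splits into intervals by Gabriel's theorem, which also holds for infinite-dimensional representations [RT].

### 2.4. Wrapped Fukaya categories

We use the categories of Ganatra, Pardon and Shende. The following results are all the geometric input that we need. The first is the main theorem of [GP]; for $n=1$ it is the existence of simple branched covers of the disc. The others are stated in [GPS, §1].

**(W1)** Every Weinstein manifold of dimension $2n\ge 2$ is deformation equivalent to the total space $X$ of a Lefschetz fibration whose fibre $Y$ is Weinstein of dimension $2n-2$.

**(W2)** For a Weinstein pair $(X,F)$, the category $\mathcal W(X,F)$ is smooth and invariant under deformation. Up to Morita equivalence, $\mathcal W(X)$ is its dg quotient by the linking discs of $F$.

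**(W3)** If two Weinstein sectors are glued along a Weinstein hypersurface $F$, the category of the union is Morita equivalent to the homotopy pushout of their categories under $\mathcal W(F)$.

**(W4)** Let $D_{p+1}$ be the disc with $p+1$ stops. Then $\mathcal W(Y\times D_{p+1})$ is Morita equivalent to $\mathcal W(Y)\otimes A_p$. The functors from $\mathcal W(Y)$ associated with the first $p$ stops are given, up to shift, by tensoring with the $p$ simple $A_p$-modules.

**(W5)** For a Lefschetz fibration as in (W1), the thimbles form an exceptional collection generating $\mathcal W(X,Y)$.

These give the following well-known description; compare [Se, §18] and [BC2]. We include the deduction.

**Proposition 2.3.** *For a Lefschetz fibration with Weinstein fibre $Y$, the category $\mathcal W(X,Y)$ is Morita equivalent to the directed category of finitely many objects of $\operatorname{Perf}\mathcal W(Y)$.*

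*Proof.* Let $p$ be the number of critical points, with distinct critical values. Cut the base along $p$ arcs. This presents the sector $(X,Y)$ as $Y\times D_{p+1}$ with $p$ sectors $X_1,\dots,X_p$ glued on, each a Lefschetz fibration with one critical point.

By (W5), a module over $\mathcal W(X_i)$ is just a complex $U_i$. Its restriction to $\mathcal W(Y)$ is $U_i\otimes V_i$, where $V_i$ is a module whose values have finite-dimensional cohomology. Since $\mathcal W(Y)$ is smooth, $V_i$ is perfect.

By (W4), a module over $\mathcal W(Y\times D_{p+1})$ is a $\mathcal W(Y)$-module with a filtration in $p$ steps. Its restriction at the $i$-th stop is the $i$-th graded piece, up to a shift that we absorb into $V_i$. So, by (W3), a module over $\mathcal W(X,Y)$ consists of a filtered module, complexes $U_i$, and identifications $\operatorname{gr}_i\simeq U_i\otimes V_i$.

Let $T_i$ be the object with $U_i=k$ and $U_{i'}=0$ for $i'\neq i$. The $T_i$ generate. They are compact because the $V_i$ are. In the homotopy fibre product, $\hom(T_i,T_{i'})$ is $\hom(V_i,V_{i'})$ for $i<i'$, is $k$ for $i=i'$, and vanishes for $i>i'$. These identifications are induced by the functor that forgets the filtration, so they respect composition. ∎

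## 3. The barcode dimension

### 3.1. Main definitions

**Definition 3.1.** A $(\mathcal C,\mathcal C)$-bimodule is *of type A* if it is quasi-isomorphic to a finite direct sum of bimodules
$$N\otimes_{A_q}N',$$
where $q\ge1$, $N$ is a $(\mathcal C,A_q)$-bimodule and $N'$ is an $(A_q,\mathcal C)$-bimodule. No finiteness condition is imposed on $N$ or $N'$, and no bound on $q$.

**Definition 3.2.** The *length* $\ell(M)$ of a bimodule $M$ is the least $m$ such that $M$ is a retract, in the derived category, of a bimodule with a cone decomposition of length $m$ over the bimodules of type A. If there is no such $m$, then $\ell(M)=\infty$. The *barcode dimension* of $\mathcal C$ is
$$\operatorname{bdim}\mathcal C=\sup_{r\ge1}\ \ell\big(\Delta_{\mathcal C\otimes A_r}\big).$$

The diagonal of $A_r$ is of type A. Hence a finite disjoint union of copies of $k$ has barcode dimension $0$.

### 3.2. Invariance properties

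**Lemma 3.3.** *Let $U$ be a $(\mathcal C',\mathcal C)$-bimodule and $U'$ a $(\mathcal C,\mathcal C')$-bimodule.*

i. *We have $\ell(U\otimes_{\mathcal C}M\otimes_{\mathcal C}U')\le\ell(M)$. In particular, pulling back along a dg functor does not increase length.*

ii. *If $\Delta_{\mathcal C'}$ is a retract of $U\otimes_{\mathcal C}U'$, then $\operatorname{bdim}\mathcal C'\le\operatorname{bdim}\mathcal C$.*

*Proof.* The functor in i is exact, and it sends $N\otimes_{A_q}N'$ to $(U\otimes_{\mathcal C} N)\otimes_{A_q}(N'\otimes_{\mathcal C} U')$. Pull-back along $\rho:\mathcal C'\to\mathcal C$ is the case $U=\mathcal C(\rho\,\cdot,\cdot)$, $U'=\mathcal C(\cdot,\rho\,\cdot)$. For ii, apply i to $M=\Delta_{\mathcal C\otimes A_r}$ and the bimodules $U\otimes\Delta_{A_r}$ and $U'\otimes\Delta_{A_r}$. ∎

**Corollary 3.4.** *The barcode dimension is Morita invariant. Moreover, $\operatorname{bdim}\mathcal C'\le\operatorname{bdim}\mathcal C$ in each of the following cases:*

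a. *there is a cohomologically fully faithful functor $\rho:\mathcal C'\to\mathcal C$;*

b. *there is a functor $\rho:\mathcal C'\to\mathcal C$ with a left inverse in the Morita homotopy category;*

c. *$\mathcal C'$ is a dg quotient of $\mathcal C$.*

*Proof.* A Morita equivalence provides $U,U'$ with $U\otimes_{\mathcal C}U'\simeq\Delta_{\mathcal C'}$. In case a, the natural map $\Delta_{\mathcal C'}\to\rho^*\Delta_{\mathcal C}$ is an isomorphism. In case b, the left inverse splits it. In case c, restriction of modules from $\mathcal C'$ to $\mathcal C$ is fully faithful [Dr], so $\mathcal C'\otimes_{\mathcal C}\mathcal C'\simeq\Delta_{\mathcal C'}$. Lemma 3.3 ii applies each time. ∎

### 3.3. Comparison with the Rouquier dimension

**Proposition 3.5.** *If $\mathcal C$ is smooth, then $\operatorname{Rdim}\operatorname{Perf}\mathcal C\le\operatorname{bdim}\mathcal C$.*

*Proof.* We may assume that $m=\ell(\Delta_{\mathcal C})\le\operatorname{bdim}\mathcal C$ is finite.

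We first make the decomposition finite. If $N$ and $N'$ are perfect, then so is $N\otimes_{A_q}N'$, because $A_q$ has finite-dimensional morphism spaces. In general, $N$ and $N'$ are filtered homotopy colimits of perfect bimodules. Hence a morphism from a perfect bimodule to one of type A factors through a finite sum of terms $N\otimes_{A_q}N'$ with $N,N'$ perfect. Since $\Delta_{\mathcal C}$ is perfect, Lemma 2.1 shows that it is a retract of a bimodule $Z$ with a cone decomposition of length $m$ over such sums.

Let $G$ be the direct sum of the modules $N\otimes_{A_q}Q$, where $N$ runs over the finitely many left factors in this decomposition and $Q$ runs over the interval modules. Then $G$ is perfect.

Now let $P$ be a perfect $\mathcal C$-module. It is a retract of $Z\otimes_{\mathcal C}P$. This module has a cone decomposition of length $m$ whose terms are finite sums of modules
$$N\otimes_{A_q}\big(N'\otimes_{\mathcal C}P\big).$$
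Apply Lemma 2.2 to $N'\otimes_{\mathcal C}P$. It follows that each term is a direct sum, possibly infinite, of shifts of summands of $G$. A morphism from a compact object to such a sum factors through a finite subsum. By Lemma 2.1, $P$ is a retract of an object with a cone decomposition of length $m$ over $\operatorname{add}G$. ∎

## 4. Proof of the main theorem

We prove Theorem B in §§4.1–4.3. Put $m=\operatorname{bdim}\mathcal B$, which we may assume finite. We may also assume that $\mathrm{id}_{V_i}$ is a nonzero element of the complex $\mathcal B(V_i,V_i)$. To arrange this, pass to $\operatorname{Perf}\mathcal B$ and add a nonzero contractible summand to each $V_i$. This changes neither $m$ nor the quasi-equivalence type of $\mathcal A$.

Fix $r\ge1$ and put $\mathcal C=\mathcal A\otimes A_r$. We write objects of $\mathcal C$ as $x=(i,j)$ and $y=(i',j')$. We must show that $\ell(\Delta_{\mathcal C})\le m+1$.

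### 4.1. The refined filtration

Number the pairs lexicographically by $w(i,j)=(i-1)r+j$. If $\mathcal C(x,y)\ne0$, then $i\le i'$ and $j\le j'$, so $w(x)\le w(y)$. There is therefore a dg functor
$$\rho:\mathcal C\to\mathcal B\otimes A_{pr},\qquad (i,j)\mapsto\big(V_i,\,w(i,j)\big),$$
given on morphisms by the evident inclusions. Let $M$ be the pull-back of the diagonal:
$$M(x,y)=\mathcal B(V_i,V_{i'})\otimes[w(x)\le w(y)].$$
By Lemma 3.3 i,
$$\ell(M)\le m. \tag{1}$$

Let $K\subset M$ consist of all of $M(x,y)$ when $i<i'$, and of the multiples of the identity when $i=i'$. Note that $M(x,y)=0$ when $i>i'$. A morphism of $\mathcal A$ is either a multiple of an identity or strictly increases the index, so $K$ is a sub-bimodule.

Let $\pi:M\to E=M/K$ be the quotient map, and put $H_c=\mathcal B(V_c,V_c)/k\cdot\mathrm{id}$. Then
$$E(x,y)=\bigoplus_{c=1}^p\ [i=c=i']\otimes[j\le j']\otimes H_c,$$
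and the morphisms of $\mathcal A$ between distinct objects act on $E$ by zero.

**Lemma 4.1.** *The bimodule $E$ is of type A.*

*Proof.* Its $c$-th summand is $N_c\otimes_{A_r}N'_c$, where
$$N_c(x,a)=[i=c]\otimes A_r(j,a)\otimes H_c,\qquad N'_c(a,y)=A_r(a,j')\otimes[i'=c].$$
The derived tensor product agrees with the ordinary one, since $N_c(x,\cdot)$ is a representable module tensored with a complex. ∎

For a $\mathcal C$-bimodule $L$ and an $A_r$-bimodule $U$, define the pointwise product by
$$(L\cdot U)(x,y)=L(x,y)\otimes_k U(j,j').$$
If $e$ is the standard generator of a morphism space of $A_r$ and $\alpha$ is a morphism of $\mathcal A$, then $\alpha\otimes e$ acts on the first factor by $\alpha\otimes e$ and on the second by $e$. This operation is exact in each variable and preserves quasi-isomorphisms. For the constant bimodule $\mathbf 1$, with all values $k$, we have $L\cdot\mathbf 1=L$.

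**Lemma 4.2.** *There is a short exact sequence*
$$0\to\Delta_{\mathcal C}\to M\cdot\Delta_{A_r}\to E\to0 ,$$
*in which the map to $E$ is the inclusion $M\cdot\Delta_{A_r}\subset M\cdot\mathbf 1=M$ followed by $\pi$.*

*Proof.* When $j\le j'$, the inequality $w(x)\le w(y)$ is equivalent to $i\le i'$. Hence
$$(M\cdot\Delta_{A_r})(x,y)=\mathcal B(V_i,V_{i'})\otimes[i\le i']\otimes[j\le j'].$$
This surjects onto $E(x,y)$, and the kernel is $\mathcal A(i,i')\otimes[j\le j']=\mathcal C(x,y)$. ∎

### 4.2. Resolving the second filtration

Define two $A_r$-bimodules by
$$I(j,j')=\bigoplus_{s=1}^r[j\ge s]\otimes[j'\ge s],\qquad J(j,j')=\bigoplus_{s=2}^r[j\ge s]\otimes[j'\ge s-1].$$
The summand $s=1$ of $I$ is $\mathbf 1$. Let $\mathrm{pr}:I\to\mathbf 1$ be the projection onto it.

In the covariant variable there is an inclusion $[j'\ge s]\to[j'\ge s-1]$. In the contravariant variable there is a projection $[j\ge s-1]\to[j\ge s]$. Using these, define a bimodule map
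$$\partial:I\to J,\qquad (c_s)_{s\ge1}\mapsto(c_s-c_{s-1})_{s\ge2}.$$

**Lemma 4.3.** *The map $\partial$ is surjective, and $\mathrm{pr}$ identifies its kernel with $\Delta_{A_r}\subset\mathbf 1$.*

*Proof.* Suppose that $j\le j'$. Then $I(j,j')$ has coordinates $c_1,\dots,c_j$, and $\partial$ records the $j-1$ successive differences. It is onto, and its kernel is the line $c_1=\dots=c_j$.

Suppose that $j>j'$. Then the coordinates are $c_1,\dots,c_{j'}$, and $\partial$ records the successive differences together with $-c_{j'}$. It is an isomorphism. ∎

**Lemma 4.4.** *If $L$ is of type A, then so are $L\cdot I$ and $L\cdot J$.*

*Proof.* Both $I$ and $J$ are finite sums of external products $U_1(j)\otimes U_2(j')$. The pointwise product of $N\otimes_{A_q}N'$ with such a bimodule is $(N\cdot U_1)\otimes_{A_q}(N'\cdot U_2)$. ∎

For a $\mathcal C$-bimodule $L$ with a chain-level morphism $\varphi:L\to E$, put
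$$T(L,\varphi)=\operatorname{Cone}\Big(L\cdot I\xrightarrow{\ (\partial,\ \varphi\circ\mathrm{pr})\ }L\cdot J\ \oplus\ E\Big).$$
This construction is functorial for morphisms over $E$, and it preserves quasi-isomorphisms.

Take $(L,\varphi)=(M,\pi)$. By Lemma 4.3, the first component of the displayed map is onto, with kernel $M\cdot\Delta_{A_r}$. By Lemma 4.2, the second component maps this kernel onto $E$, with kernel $\Delta_{\mathcal C}$. Therefore
$$T(M,\pi)\simeq\Delta_{\mathcal C}[1]. \tag{2}$$

### 4.3. Counting the cones

By (1), $M$ is a retract of a bimodule $L$ with a cone decomposition of length $m$ over the bimodules of type A. We may take $L$ to be cofibrant and filtered by sub-bimodules
$$0=L_{-1}\subset L_0\subset\dots\subset L_m=L,$$
with each $\operatorname{gr}_a=L_a/L_{a-1}$ of type A. The retraction is then represented by a chain-level morphism $v:L\to M$. There are also a cofibrant bimodule $M'$ and a morphism $u:M'\to L$ such that $vu$ is a quasi-isomorphism.

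The composition
$$T(M',\pi vu)\to T(L,\pi v)\to T(M,\pi)$$
is a quasi-isomorphism. By (2), $\Delta_{\mathcal C}[1]$ is thus a retract of $T(L,\pi v)$.

It remains to decompose $T(L,\pi v)$. Put $L_{m+1}=L$, and consider the sub-bimodules
$$T_a=\operatorname{Cone}\big(L_{a-1}\cdot I\longrightarrow L_a\cdot J\oplus E\big),\qquad 0\le a\le m+1 .$$
They increase with $a$, and $T_{m+1}=T(L,\pi v)$. The first one is
$$T_0=L_0\cdot J\ \oplus\ E .$$
For $a\ge1$, the quotient $T_a/T_{a-1}$ is the cone of the induced map $\operatorname{gr}_{a-1}\cdot\, I\to\operatorname{gr}_a\cdot\, J$. This map vanishes, because $\partial$ sends $L_{a-1}\cdot I$ into $L_{a-1}\cdot J$. Hence
$$T_a/T_{a-1}=(\operatorname{gr}_{a-1}\cdot\, I)[1]\ \oplus\ \operatorname{gr}_a\cdot\, J .$$

By Lemmas 4.1 and 4.4, $T_0$ and all these quotients are of type A. So $\ell(\Delta_{\mathcal C})\le m+1$. As $r$ was arbitrary, Theorem B is proved. ∎

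### 4.4. Proof of Theorem A

We first show, by induction on $n$, that $\operatorname{bdim}\mathcal W(X)\le n$ for every Weinstein manifold $X$ of dimension $2n$.

If $n=0$, then $X$ is a finite set, and the barcode dimension is $0$. For $n\geq1$, use (W1) to present $X$ as a Lefschetz fibration with fibre $Y$. Give $Y$ the induced grading and orientation data. Then
$$\operatorname{bdim}\mathcal W(X)\ \le\ \operatorname{bdim}\mathcal W(X,Y)\ \le\ \operatorname{bdim}\mathcal W(Y)+1\ \le\ n .$$
The first inequality follows from (W2) and Corollary 3.4 c. The second follows from Proposition 2.3, Theorem B and Morita invariance. The third is the induction hypothesis.

Now let $(X,F)$ be a Weinstein pair. Glue two copies of the associated sector along $F$. The result is a Weinstein manifold $X'$ of dimension $2n$ [El, §3], and it inherits grading and orientation data. The gluing map is the identity of $F$ times a half-turn of $T^*[0,1]$. The two functors $\mathcal W(F)\to\mathcal W(X,F)$ therefore agree up to a shift, which we absorb into the second copy.

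By (W3), $\mathcal W(X')$ is Morita equivalent to the homotopy pushout of two copies of the same functor $\mathcal W(F)\to\mathcal W(X,F)$. The fold map of this pushout is a left inverse to $\mathcal W(X,F)\to\mathcal W(X')$. By Corollary 3.4 b,
$$\operatorname{bdim}\mathcal W(X,F)\le\operatorname{bdim}\mathcal W(X')\le n .$$
Since $\mathcal W(X,F)$ is smooth, Proposition 3.5 gives Theorem A. ∎

### 4.5. Proof of Corollary 1.2

We apply the following form of Theorem B twice.

**Lemma 4.5.** *Let $\mathcal C$ be generated by an exceptional collection $E_1,\dots,E_p$. Let $\rho:\mathcal C\to\mathcal B$ be a dg functor that is a quasi-isomorphism on $\mathcal C(E_i,E_{i'})$ for all $i<i'$. Then $\operatorname{bdim}\mathcal C\le\operatorname{bdim}\mathcal B+1$.*

*Proof.* The category $\mathcal C$ is Morita equivalent to the directed category of the $E_i$. The functor $\rho$ gives a quasi-equivalence from this to the directed category of the $\rho(E_i)$. ∎

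Let $D\subset S$ be the anticanonical cycle. Let $\nu:\tilde D\to D$ be its normalization, $\Sigma$ its set of nodes, and $\tilde\Sigma=\nu^{-1}(\Sigma)$. Each component of $\tilde D$ is a projective line containing exactly two points of $\tilde\Sigma$.

*Step 1: $\operatorname{bdim}\operatorname{Perf}D\le1$.* We use the categorical resolution of Burban and Drozd [BD], in the following form. Let $\mathcal G$ be the dg category of triples $(P,U,\phi)$, where $P\in\operatorname{Perf}\tilde D$, $U\in\operatorname{Perf}\Sigma$, and $\phi:P|_{\tilde\Sigma}\to\nu^*U$ is closed of degree zero. The morphism complex from $(P,U,\phi)$ to $(P',U',\phi')$ is the homotopy fibre of
$$\hom(P,P')\oplus\hom(U,U')\longrightarrow\hom(P|_{\tilde\Sigma},\nu^*U'),\qquad (f,g)\mapsto\phi' f-g\phi .$$
The exact sequence
$$0\to\mathcal O_D\to\nu_*\mathcal O_{\tilde D}\oplus\mathcal O_\Sigma\to\nu_*\mathcal O_{\tilde\Sigma}\to0$$
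shows that $P\mapsto(\nu^*P,P|_\Sigma,\mathrm{id})$ is a cohomologically fully faithful functor $\operatorname{Perf}D\to\mathcal G$.

Every triple is an extension of $(P,0,0)$ by $(0,U,0)$. Thus $\mathcal G$ is generated by the exceptional collection consisting of:

- the objects $(\mathcal O_C,0,0)$, for the components $C$ of $\tilde D$;
- then the objects $(\mathcal O_C(1),0,0)$;
- then the objects $(0,k_\sigma,0)$, for $\sigma\in\Sigma$.

Consider the functor $\rho:\mathcal G\to\operatorname{Perf}\tilde\Sigma$ given by $\rho(P,U,\phi)=\operatorname{Cone}(\phi)[-1]$. We check the hypothesis of Lemma 4.5.

- On morphisms from $\mathcal O_C$ to $\mathcal O_C(1)$, it is evaluation of $H^0(\mathbb P^1,\mathcal O(1))$ at two distinct points. This is an isomorphism.
- On morphisms from $(P,0,0)$ to $(0,U,0)$, both sides are $\hom(P|_{\tilde\Sigma},\nu^*U)[-1]$, and $\rho$ identifies them.
- For line bundles on different components, and for different nodes, both sides vanish.

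Since $\operatorname{bdim}\operatorname{Perf}\tilde\Sigma=0$, we get $\operatorname{bdim}\mathcal G\le1$. Corollary 3.4 a completes this step.

*Step 2: $\operatorname{bdim}\operatorname{Perf}S\le2$.* A smooth projective rational surface has a full exceptional collection $E_1,\dots,E_p$ [Or1]. For $i<i'$, Serre duality gives
$$\operatorname{RHom}(E_i,E_{i'}\otimes\omega_S)\simeq\operatorname{RHom}(E_{i'},E_i)^\vee[-2]=0 .$$
The sequence $0\to\omega_S\to\mathcal O_S\to\mathcal O_D\to0$ now shows that restriction to $D$ satisfies the hypothesis of Lemma 4.5. By Step 1, $\operatorname{bdim}\operatorname{Perf}S\le2$.

The category $\operatorname{Perf}S$ is smooth, so Proposition 3.5 gives $\operatorname{Rdim}D^b\mathrm{Coh}(S)\le2$. The reverse inequality is Rouquier's lower bound. ∎
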